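\documentclass[11pt, oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amsfonts, amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{namedtheorem}{\theoremname}
\newcommand{\theoremname}{}
\newenvironment{named}[1]{\renewcommand{\theoremname}{#1}\begin{namedtheorem}}{\end{namedtheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{prob}[theorem]{Problem}

\newcommand{\dist}{\mathsf{d}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calB}{\mathcal{B}}

\begin{document}

\title[Growth gaps and random groups]{Growth gaps and the phase transition of random groups at density $1/4$}
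\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a random group in Gromov's density model acts freely and cocompactly on a CAT(0) cube complex at every density below $1/4$, and has Kazhdan's property (T) at every density above $1/4$.

It follows that $1/4$ is the density at which a uniform gap opens between the growth rate of the group and those of its infinite index quasiconvex subgroups. We give an explicit bound on this gap, and extend the theorem on property (T) to random quotients of all non-elementary hyperbolic groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a group with a fixed finite generating set, and write $|g|$ for word length. The \emph{growth rate} of a subgroup $H \subset G$ is
\[
\lambda_H = \limsup_{n \to \infty} \sqrt[n]{\#\{h \in H : |h| \le n\}}.
\]
Dahmani, Futer, and Wise \cite{DFW} proved that $\lambda_H < \lambda_G$ when $G$ is non-elementary hyperbolic and $H$ is quasiconvex of infinite index. They also raised the question of when this inequality is uniform. We say that $G$ has a \emph{growth gap} if the supremum of $\lambda_H$ over all such $H$ is less than $\lambda_G$.

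The known answers come from two opposite sources. Hyperbolic groups with Kazhdan's property (T) have a growth gap, by work of Corlette \cite{Corlette} and of Coulon, Dal'Bo, and Sambusetti \cite{CDS}. Fundamental groups of compact special cube complexes have none, by work of Li and Wise \cite{LiWise}. We show that these two sources account for the generic hyperbolic group at every density but one.

Fix $m \geq 2$, and put $q = 2m-1$. A \emph{random group at density $d \in (0,1/2)$} has $m$ generators and $\lfloor q^{d\ell} \rfloor$ relators, chosen independently and uniformly among the cyclically reduced words of length $\ell$. A statement holds \emph{with overwhelming probability} if its probability tends to $1$ as $\ell \to \infty$. Ollivier's survey \cite{Oll05} is a general reference for this model.

\begin{theorem}\label{Thm:Cubulated}
Let $d < 1/4$. With overwhelming probability, a random group at density $d$ acts freely and cocompactly on a CAT(0) cube complex.
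\end{theorem}

\begin{theorem}\label{Thm:Kazhdan}
Let $d > 1/4$. With overwhelming probability, a random group at density $d$ has property (T).
\end{theorem}

A group with property (T) fixes a point whenever it acts on a CAT(0) cube complex. Thus each of these theorems shows that the other is sharp. By Agol's theorem \cite{Agol}, the groups in Theorem~\ref{Thm:Cubulated} are virtually special. In particular, they are residually finite and linear over $\ZZ$.

For growth rates, we obtain the following dichotomy.

\begin{theorem}\label{Thm:Growth}
Let $G$ be a random group at density $d$, with its given generators, and let $\eta > 0$. The following hold with overwhelming probability.
\begin{enumerate}
\item If $d < 1/4$, there are infinite index quasiconvex subgroups $H_j \subset G$ with $\lambda_{H_j} \to \lambda_G$.
\item If $d > 1/4$, every infinite index subgroup $H \subset G$ satisfies
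\[
\lambda_H \le (\lambda_G)^{5/4 - d + \eta}.
\]
\end{enumerate}
\end{theorem}

Neither side of the transition is confined to this model. Theorem~\ref{Thm:Cubulated} follows from a deterministic cubulation criterion, Theorem~\ref{Thm:Criterion}. Theorem~\ref{Thm:Kazhdan} has the following analogue for groups with the rapid decay property. This class contains the hyperbolic groups, the cocompactly cubulated groups, and the mapping class groups; see \cite{Chatterji}.

\begin{theorem}\label{Thm:Quotients}
Let $\Gamma$ be a finitely generated group with exponential growth and rapid decay. Let $B_\ell$ be the ball of radius $\ell$ in any word metric, and let $d > 1/4$. With overwhelming probability, the quotient of $\Gamma$ by the normal closure of $\lfloor |B_\ell|^d \rfloor$ independent uniform elements of $B_\ell$ has property (T).
\end{theorem}

\subsection{Earlier work}
Ollivier and Wise \cite{OW} cubulated random groups for $d < 1/6$, and showed that property (T) fails for $d < 1/5$. Their walls join antipodal edges of each $2$--cell, and cease to be embedded above density $1/5$. Mackay and Przytycki \cite{MP} introduced the idea of rerouting walls inside clusters of heavily overlapping cells, and obtained non-trivial actions on cube complexes for $d < 5/24$. Montee \cite{Montee} obtained non-trivial cocompact actions for $d < 3/14$. Ashcroft's preprint \cite{AshBelow} gives the failure of property (T) for $d < 1/4$, as conjectured by Przytycki; we do not use that result. As far as we know, $1/6$ has remained the best bound for a proper action.

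In the other direction, \.Zuk \cite{Zuk} established property (T) for $d > 1/3$, with the passage to Gromov's model completed in \cite{KK, AshTypes}. Ashcroft \cite{AshQuot} extended this bound to random quotients of hyperbolic groups.

\subsection{Walls below density $1/4$}
In a bounded set of cells at density $d<1/4$, the average cell shares less than half of its boundary with the others. So only a bounded number of cells can \emph{lean} on a given cell $C$, in the sense that each has more than half of its boundary covered by $C$ and the others. These cells form the \emph{hull} of $C$. Similar closures appear in Hrushovski's constructions \cite{Hrushovski}. In Section~\ref{Sec:Hulls}, we show that membership in hulls is a partial order on cells.

In Section~\ref{Sec:Walls}, we draw the walls cell by cell, in this order. When the turn of $C$ comes, some of its edges may already be joined through its hull. We leave those alone, and pair the remaining edges antipodally among themselves. A wall that came back close to itself would then produce too many cells leaning on a short path. Section~\ref{Sec:Cubulation} shows that these walls separate well enough to give a proper action.

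\subsection{Spectra above density $1/4$}
\.Zuk's method cuts each relator into three pieces, and uses the expansion of a random graph on words of length $\ell/3$. We cut each relator into two pieces of slightly different lengths $n<n'$. In any unitary representation of $G$, these pieces move each vector by the same amount. Expansion of a random graph on words of length $\ell/4$ shows that the pieces behave like uniform words. Hence the averaging operators over the spheres of radii $n$ and $n'$ nearly agree, which forces a spectral gap. This is carried out in Section~\ref{Sec:Kazhdan}, which is independent of Sections~\ref{Sec:Hulls}--\ref{Sec:Cubulation}.

Section~\ref{Sec:Growth} derives Theorem~\ref{Thm:Growth}, and Section~\ref{Sec:Problems} lists some open problems.

\section{Random Group Background}\label{Sec:Background}

Let $X$ be a combinatorial $2$--complex. The word \emph{cell} will always mean $2$--cell, and distances $\dist$ are measured in the graph $X^{(1)}$. Suppose that every cell $C$ is bounded by an embedded cycle, and write $\partial C$ for the set of edges of that cycle.

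Given a finite set $T$ of cells, let $\deg_T(e)$ be the number of cells of $T$ containing the edge $e$. We call $e$ \emph{free in $T$} if $\deg_T(e) = 1$. The mod $2$ boundary $\partial T$ is the set of edges of odd degree. It contains all the free edges.

For a random group $G$, we take $X$ to be the universal cover of the presentation complex. The next theorem is due to Gromov \cite{Gromov} and Ollivier \cite{Oll04}. See \cite{Oll07} for the constants, and \cite{Oll06} for the growth rate.

\begin{theorem}\label{Thm:Hyperbolic}
Let $d < 1/2$ and $\eta > 0$. There is a constant $A = A(d) \geq 1$ such that the following hold with overwhelming probability. The group $G$ is torsion-free, and $\lambda_G \geq q^{1-\eta}$. The graph $X^{(1)}$ is $A\ell$--hyperbolic. Every closed path of length $n$ bounds a van Kampen diagram with at most $An/\ell$ cells.
\end{theorem}

We also need Odrzyg\'o\'zd\'z's non-planar form of Ollivier's isoperimetric inequality \cite{Odr}. The version below is recorded in \cite[Section 2]{MP}. The statement about embedded cycles is from \cite[Section 1]{OW}.

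\begin{theorem}\label{Thm:Nonplanar}
Let $d < 1/4$ and $\eta, K > 0$. With overwhelming probability, every cell of $X$ is bounded by an embedded cycle, and every set $T$ of at most $K$ cells satisfies
\[
\sum_{e \,:\, \deg_T(e) \geq 1} (\deg_T(e) - 1) \le (d + \eta)\, \ell\, |T|.
\]
\end{theorem}

The cubulation uses only the following consequences of these theorems.

\begin{definition}\label{Def:Sparse}
Let $X$ be a simply connected $2$--complex whose cells are bounded by embedded cycles of the same even length $\ell$. We call $X$ \emph{$(A,\epsilon,K)$--sparse} if
\begin{enumerate}
\item[(S1)] $X^{(1)}$ is $A\ell$--hyperbolic;
\item[(S2)] every closed path of length $n$ equals $\partial D$ mod $2$, for some set $D$ of at most $An/\ell$ cells;
\item[(S3)] every set $T$ of at most $K$ cells has at least $(\frac12 + \epsilon)\ell |T|$ free edges.
\end{enumerate}
\end{definition}

\begin{corollary}\label{Cor:Sparse}
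Let $d < 1/4$, and put $\epsilon = 1/4 - d$. Subdivide every edge of $X$ in two. For each $K$, the resulting complex is $(A(d), \epsilon, K)$--sparse with overwhelming probability.
\end{corollary}

\begin{proof}
Subdivision doubles all lengths and makes the perimeter even, so it suffices to check (S1)--(S3) before subdividing. Theorem~\ref{Thm:Hyperbolic} gives the first two. An edge of degree at least $2$ satisfies $\deg_T(e) \le 2(\deg_T(e) - 1)$. So Theorem~\ref{Thm:Nonplanar}, with $\eta = \epsilon/2$, shows that $T$ has at least $(1 - 2d - \epsilon)\ell|T| = (\frac12 + \epsilon)\ell|T|$ free edges.
\end{proof}

\begin{theorem}[Cubulation criterion]\label{Thm:Criterion}
For all $A \geq 1$ and $0 < \epsilon < 1/2$, there is a constant $K$ with the following property. If a group $G$ acts freely, cellularly, and cocompactly on an $(A,\epsilon,K)$--sparse complex, then $G$ acts properly and cocompactly on a CAT(0) cube complex.
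\end{theorem}

It matters that $K$ does not depend on $\ell$. To pass from bounded sets of cells to long walls, we use the local-to-global principle and stability of quasigeodesics \cite[Chapter 5]{GH}, applied to the metric $\dist/\ell$.

\begin{lemma}\label{Lem:LocalGlobal}
There are constants $\kappa \geq 1$ and $N \geq \kappa(\kappa+1)$, depending only on $A$ and $\epsilon$, with the following property. Let $x_0, \ldots, x_n$ be points of an $A\ell$--hyperbolic graph such that
\[
\tfrac{\epsilon}{2}\, \ell\, |i-j| \le \dist(x_i,x_j) \le \ell\, |i-j| \qquad \text{whenever } |i-j| \le N.
\]
Then $\dist(x_i,x_j) \geq (|i-j|/\kappa - \kappa)\ell$ for all $i,j$. Moreover, every $x_i$ lies within $\kappa \ell$ of any geodesic from $x_0$ to $x_n$.
\end{lemma}

\section{The hull of a cell}\label{Sec:Hulls}

Throughout Sections~\ref{Sec:Hulls}--\ref{Sec:Cubulation}, the group $G$ acts on an $(A,\epsilon,K)$--sparse complex $X$ as in Theorem~\ref{Thm:Criterion}. We assume that
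\begin{equation}\label{Eqn:K1}
K \geq (1 + 1/\epsilon)(1 + 2A)N.
\end{equation}
In particular, $K \geq 2/\epsilon$. One more lower bound on $K$ will be imposed in \eqref{Eqn:K2}.

\begin{definition}
Let $S$ be a set of edges and $T$ a finite set of cells. An edge is \emph{exposed} if it is free in $T$ and does not belong to $S$. We say that $T$ \emph{leans on $S$} if every cell of $T$ has fewer than $\ell/2$ exposed edges.
\end{definition}

A finite union of sets leaning on $S$ also leans on $S$. If $T$ leans on $\partial C$, then so does $T - \{C\}$.

\begin{lemma}\label{Lem:Lean}
If $T$ leans on $S$ and $|T| \le K$, then $\epsilon \ell |T| \le |S|$.
\end{lemma}

\begin{proof}
Every free edge is exposed or lies in $S$. Hence (S3) gives $(\frac12 + \epsilon)\ell|T| \le \frac12 \ell |T| + |S|$.
\end{proof}

Fix a cell $C$, and consider the sets of at most $K$ cells that lean on $\partial C$ and do not contain $C$. By Lemma~\ref{Lem:Lean}, each has at most $1/\epsilon \le K/2$ elements. So this family is closed under pairwise unions, and has a largest member. We call it the \emph{hull} $h(C)$. The \emph{rank} of $C$ is the number $|h(C)| \le 1/\epsilon$. Rank is $G$--invariant.

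We will use the following immediate consequence of the definition:
\begin{equation}\label{Eqn:HullCovered}
\parbox{0.8\textwidth}{if $T \supset \{C\} \cup h(C)$, then every cell of $h(C)$ has fewer than $\ell/2$ edges that are free in $T$.}
\end{equation}
Also, the union of $C$ and its hull is connected. Indeed, the cells of a component missing $C$ would lean on the empty set, contrary to Lemma~\ref{Lem:Lean}.

\begin{lemma}\label{Lem:Order}
If $D \in h(C)$, then $h(D) \subsetneq h(C)$. In particular, $D$ has smaller rank than $C$.
\end{lemma}

\begin{proof}
Let $T = h(C) \cup h(D)$, so $|T| \le K$. By \eqref{Eqn:HullCovered}, each cell of $h(D)$ has fewer than $\ell/2$ edges free in $T$. Thus $T$ leans on $\partial C$.

If $C$ belonged to $T$, then \eqref{Eqn:HullCovered} would apply to the cells of $h(C)$ as well. The non-empty set $T$ would then lean on the empty set, which is impossible. So $C \notin T$, and maximality gives $T \subset h(C)$. The inclusion $h(D) \subset h(C)$ is strict because $D \notin h(D)$.
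\end{proof}

\begin{example}\label{Ex:Theta}
Suppose that cells $D_1, D_2$ share a path of length $a\ell$, ending at a vertex $v$. Let a third cell $C$ contain a path of length $b\ell$ centered at $v$, with one half in $D_1$ only and the other half in $D_2$ only. If $a + b/2 > 1/2$, then $\{D_1, D_2\} \subset h(C)$.

In this situation, an antipodal wall can leave $C$, cross $D_1$ and $D_2$, and come back to $C$. Such configurations are the obstruction found in \cite{OW} above density $1/5$. The construction below treats $D_1$ and $D_2$ before $C$, so this return is already visible when the walls of $C$ are drawn.
\end{example}

\section{Construction of walls}\label{Sec:Walls}

\subsection{Ports and chords}

\begin{construction}\label{Const:Walls}
We build an increasing sequence of $G$--invariant graphs $\calW_k$. The vertices of each graph are the edges of $X$. The edges of $\calW_k$ are called \emph{chords}, and each chord belongs to a cell of rank less than $k$. The graph $\calW_0$ has no chords.

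Suppose that $\calW_k$ has been built, and let $C$ be a cell of rank $k$. From each component of $\calW_k$ that contains an odd number of edges of $\partial C$, select one of those edges. The selected edges are the \emph{ports} of $C$. Since $\ell$ is even, there is an even number $2s \le \ell$ of them. List them in cyclic order as $p_1, \ldots, p_{2s}$, and join $p_i$ to $p_{i+s}$ by a chord of $C$, for $1 \le i \le s$.

Since $G$ acts freely on cells, these choices can be made equivariantly. Adding the chords of all cells of rank $k$ produces $\calW_{k+1}$. Ranks are bounded, so the sequence stabilizes at a graph $\calW$. A \emph{wall} is a component of $\calW$. We also view a wall as a set of edges of $X$.
\end{construction}

\begin{lemma}\label{Lem:Separates}
Every wall $W$ determines a partition of $X^{(0)}$ into two sets, such that an edge joins the two sets if and only if it belongs to $W$.
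\end{lemma}

\begin{proof}
Let $C$ have rank $k$. Since $W$ is a union of components of $\calW_k$, the number $|W \cap \partial C|$ has the same parity as the number of ports of $C$ in $W$. The latter is even, because chords pair the ports. Thus $W$ is a mod $2$ cocycle. It is a coboundary because $X$ is simply connected.
\end{proof}

The midpoints of the two ends of a chord cut the boundary of its cell into two closed arcs, called the \emph{sides} of the chord. Each side meets $s+1$ consecutive ports. Therefore,
\begin{equation}\label{Eqn:Sides}
\parbox{0.8\textwidth}{a side of a chord of $C$ misses fewer than $\ell/2$ ports of $C$, and meets at least one end of every chord of $C$.}
\end{equation}

We call a cell $C$ \emph{good} if every edge of $\partial C$ that is not a port lies in some cell of $h(C)$. We will see that all cells are good.

\subsection{Galleries}
A \emph{gallery} of length $n \geq 1$ is a sequence
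\[
\omega = (e_0, C_1, e_1, \ldots, C_n, e_n),
\]
where a chord of $C_i$ joins $e_{i-1}$ to $e_i$, and $C_i \neq C_{i+1}$. Distinct chords of a cell have disjoint ends, so galleries are the same as non-backtracking paths in $\calW$. The gallery is \emph{simple} if all the $C_i$ are distinct. We write $x_i$ for the midpoint of $e_i$.

Let $\sigma_0$ be a path in $X^{(1)}$ from $x_n$ to $x_0$, made of half-edges. A \emph{filling} of $(\omega,\sigma_0)$ is a finite set $D$ of cells such that
\begin{equation}\label{Eqn:Filling}
\partial D = \sigma_0 + \sigma_1 + \cdots + \sigma_n
\end{equation}
as mod $2$ sums of half-edges, where $\sigma_i$ is some side of the $i$-th chord. Let $T(\omega, D)$ consist of the cells $C_i$, the cells of $D$, and the hulls of all these cells. By Lemma~\ref{Lem:Order}, this set contains the hull of each of its members.

\begin{lemma}\label{Lem:Cover}
Let $\omega$ be a simple gallery whose cells are good, and let $D$ be a filling of $(\omega,\sigma_0)$. Let $S$ be a set of edges containing every half-edge of $\sigma_0$. Then $T(\omega,D)$ leans on $S$. Moreover, no chord of any $C_i$ has two exposed ends.
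\end{lemma}

\begin{proof}
If $C_i \in D$, remove it from $D$ and replace $\sigma_i$ by the other side. This preserves both \eqref{Eqn:Filling} and $T(\omega,D)$. So we may assume that no $C_i$ lies in $D$.

By \eqref{Eqn:Filling}, each half-edge of a cell of $D$ lies in $S$, in some $C_i$, or in another cell of $D$. Thus the cells of $D$ have no exposed edges. The cells that come from hulls have fewer than $\ell/2$ exposed edges, by \eqref{Eqn:HullCovered}.

It remains to consider $C_i$. By \eqref{Eqn:Filling}, each half-edge of $\sigma_i$ lies in $S$, in a cell of $D$, or in some $C_j$ with $j \neq i$. All these cells differ from $C_i$, since $\omega$ is simple. Hence no edge meeting $\sigma_i$ is exposed. Since $C_i$ is good, its exposed edges are ports. Now \eqref{Eqn:Sides} gives both conclusions.
\end{proof}

\begin{proposition}\label{Prop:Walls}
Every cell is good. Every gallery is simple, and its points $x_0, \ldots, x_n$ satisfy the conclusions of Lemma~\ref{Lem:LocalGlobal}.
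\end{proposition}

\begin{proof}
We use induction on $k$. Assume that all cells of rank less than $k$ are good, which is vacuous for $k=0$. We prove the assertions about galleries in $\calW_k$, and then show that the cells of rank $k$ are good. All galleries in this proof lie in $\calW_k$.

\smallskip
\emph{Step 1.} Let $\omega$ be a simple gallery of length $n \le N$. We claim that
\begin{enumerate}
\item[(a)] $\dist(x_0,x_n) \geq \epsilon \ell n/2$;
\item[(b)] if $e_0, e_n \in \partial C$, then every $C_i \neq C$ belongs to $h(C)$.
\end{enumerate}
For any closing path $\sigma_0$ of length at most $N\ell$, condition (S2) provides a filling $D$ with $|D| \le 2AN$. By \eqref{Eqn:K1}, the set $T = T(\omega,D)$ has at most $K$ cells.

For (a), take $\sigma_0$ to be a geodesic, and let $S$ be the set of edges that it traverses at least halfway. Then $|S| \le 2\dist(x_0,x_n)$. Lemmas~\ref{Lem:Cover} and~\ref{Lem:Lean} give $\epsilon \ell n \le \epsilon \ell |T| \le |S|$. For (b), take $\sigma_0$ in the boundary of $C$. Then $T - \{C\}$ leans on $\partial C$, so it is contained in $h(C)$.

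\smallskip
\emph{Step 2.} We show that every gallery of length at most $N$ is simple. Otherwise, choose a closest pair of repeated cells. This gives a subgallery
\[
(e, C, e_0, C_1, \ldots, C_n, e_n, C, e'), \qquad 1 \le n \le N,
\]
in which $C, C_1, \ldots, C_n$ are distinct. By (a), the ports $e_0$ and $e_n$ of $C$ are different. By (b) and Lemma~\ref{Lem:Order}, each $C_i$ has rank less than the rank $r$ of $C$. So $e_0$ and $e_n$ lie in the same component of $\calW_r$. But Construction~\ref{Const:Walls} selects at most one port of $C$ from that component, a contradiction.

\smallskip
\emph{Step 3.} By Step 2 and (a), Lemma~\ref{Lem:LocalGlobal} applies to every gallery. If both end edges of a gallery lie in one cell, then $\dist(x_0,x_n) \le \ell$, and hence
\begin{equation}\label{Eqn:Short}
n \le \kappa(\kappa+1) \le N.
\end{equation}
A gallery with a repeated cell has a subgallery whose first and last cells coincide. This is ruled out by \eqref{Eqn:Short} and Step 2. So all galleries are simple.

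\smallskip
\emph{Step 4.} Let $C$ have rank $k$, and suppose that $e \in \partial C$ is not a port. The component of $\calW_k$ containing $e$ must contain another edge of $\partial C$. Join $e$ to that edge by a gallery. By \eqref{Eqn:Short}, its length is at most $N$. Its first cell contains $e$, and differs from $C$ because its rank is less than $k$. By (b), this cell belongs to $h(C)$. Thus $C$ is good.
\end{proof}

\begin{corollary}\label{Cor:Quasiconvex}
There are finitely many $G$--orbits of walls. Every wall is quasiconvex in $X^{(1)}$, and its stabilizer acts on it cocompactly.
\end{corollary}

\begin{proof}
The walls form a $G$--invariant partition of the edges of $X$, and there are finitely many orbits of edges. This gives the first and last assertions. Any two edges of a wall are joined by a gallery, which is a uniform quasigeodesic by Proposition~\ref{Prop:Walls}.
\end{proof}

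\section{The cubulation}\label{Sec:Cubulation}

To obtain a proper action, we need many walls that cross a given geodesic exactly once. Fix a finite geodesic edge path $\gamma$ of positive length, which we also view as a set of edges.

\subsection{Galleries that return to a geodesic}
Call a gallery \emph{returning} if both of its end edges belong to $\gamma$.

\begin{lemma}\label{Lem:Thin}
There is a constant $\beta = \beta(A,\epsilon)$ with the following property. Every returning gallery $\omega$, closed by a path in $\gamma$, has a filling $D$ such that at most $\beta j$ cells of $T(\omega,D)$ meet any ball of radius $j\ell$, for all $j \geq 1$.
\end{lemma}

\begin{proof}
Join each $x_i$ to $\gamma$ by a shortest path. By Proposition~\ref{Prop:Walls}, its length is at most $\kappa\ell$. Let $\sigma_i$ be a shorter side of the $i$-th chord. Together with two of these paths and a subpath of $\gamma$, it forms a loop of length at most $(4\kappa+1)\ell$. By (S2), this loop equals $\partial D_i$ mod $2$, where $|D_i| \le A(4\kappa+1)$. We may discard any connected component of $D_i$ that misses the loop, since such a component has empty boundary.

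The mod $2$ sum $D$ of the sets $D_i$ is a filling. There is a constant $c = c(A,\epsilon)$ such that $C_i$, the cells of $D_i$, and their hulls comprise at most $c$ cells, all contained in the ball of radius $c\ell$ about $x_i$. If the cells associated with indices $i$ and $i'$ meet the same ball of radius $j\ell$, then Proposition~\ref{Prop:Walls} gives $|i - i'| \le \kappa(2j + 2c + \kappa)$. The lemma follows.
\end{proof}

Choose such a filling for each returning gallery, and call the resulting set $T(\omega,D)$ a \emph{block}. By Lemma~\ref{Lem:Cover}, every block leans on $\gamma$. There are finitely many returning galleries. Let $\calH$ be the union of all blocks, so $\calH$ also leans on $\gamma$.

\begin{lemma}\label{Lem:Half}
Let $C \in \calH$. Suppose that every edge of $\gamma \cap \partial C$ is the initial edge of a returning gallery. Then at most $\ell/2$ edges of $C$ are free in $\calH$.
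\end{lemma}

\begin{proof}
Among the edges of $C$ that are free in $\calH$, let $V$ consist of those in $\gamma$, and $U$ of the rest. Since $\calH$ leans on $\gamma$, we have $|U| < \ell/2$. So we may assume that $V \neq \emptyset$. Since $C$ is good and $h(C) \subset \calH$, every edge in $U \cup V$ is a port. For a port $e$, write $e^*$ for the other end of its chord in $C$.

Let $v \in V$, and take a returning gallery starting at $v$. Its first cell is $C$, because $v$ is free. If $v^* \notin \gamma$, the gallery continues from $v^*$ into another cell of $\calH$. Thus $v^* \notin U$, and no chord of $C$ joins $V$ to $U$. Applying the last assertion of Lemma~\ref{Lem:Cover} to the same gallery shows that no chord of $C$ joins $U$ to $U$.

If no chord of $C$ joins $V$ to $V$ either, then $e \mapsto e^*$ injects the free edges of $C$ into the non-free ones, and we are done.

Otherwise, take a chord with both ends in $V$. Let $\sigma_0$ be the subpath of $\gamma$ between the midpoints of its ends, and let $\sigma, \sigma'$ be its sides. By (S2), we have $\sigma_0 + \sigma = \partial D$ with $|D| \le 2A$. Exchanging the sides if necessary, we may assume that $C \notin D$. The boundary of $D \cup \{C\}$ is $\sigma_0 + \sigma'$. Since $\gamma$ is geodesic, its length is at most
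\[
|\sigma_0| + |\sigma'| \le |\sigma| + |\sigma'| = \ell.
\]
By (S3), the set $D \cup \{C\}$ therefore has only one cell. So $D$ is empty, and $\sigma = \sigma_0$ lies in $\gamma$.

By \eqref{Eqn:Sides}, every chord of $C$ now has an end in $\gamma$. Hence $u \mapsto u^*$ injects $U$ into $(\gamma \cap \partial C) - V$. It follows that $|U| + |V| \le |\gamma \cap \partial C|$. This is at most $\ell/2$, because $\gamma$ is geodesic and the boundary of $C$ has diameter at most $\ell/2$.
\end{proof}

\subsection{Linear separation}
If every edge of $\gamma$ began a returning gallery and $|\calH| \le K$, then Lemma~\ref{Lem:Half} would contradict (S3). We have no bound on $|\calH|$, so we localize this argument.

Put $\theta = 1 - 2\epsilon$. Choose integers $M \geq 2$, then $B$, and then $J > M$, so that
\begin{equation}\label{Eqn:Constants}
6 \sum_{j \geq M} j\, \theta^{j-1} < \frac12, \qquad
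B > 1 + 6 \sum_{j \geq M} j\, \theta^{j-M}, \qquad
\theta^{J-M} B \beta J < \frac12 .
\end{equation}
These constants depend only on $A$ and $\epsilon$. Our last requirement on $K$ is
\begin{equation}\label{Eqn:K2}
K \geq B\beta J.
\end{equation}

\begin{proposition}\label{Prop:Separation}
For every vertex $p$ of $\gamma$, there is an edge $e \in \gamma$ within distance $M\ell$ of $p$ whose wall contains no other edge of $\gamma$.
\end{proposition}

\begin{proof}
Suppose not. Then every edge of $\gamma$ within $M\ell$ of $p$ begins a returning gallery. For any set $T$ of cells, let $T_j$ consist of those that meet the closed ball of radius $j\ell$ about $p$.

Choose $\min\{B, |\calH_M|\}$ cells of $\calH_M$, and a block containing each one. Let $T$ be the union of these blocks, and put $t_j = |T_j|$. Then $T$ leans on $\gamma$, and Lemma~\ref{Lem:Thin} gives $t_J \le B\beta J \le K$.

Let $f(C)$ be the number of edges of $C$ that are free in $T$, and define
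\[
y_j = \frac{1}{\ell} \sum_{C \in T_j} \max\{0,\, f(C) - \ell/2\}.
\]
Since $T$ leans on $\gamma$, the summand for $C$ is at most the number of its free edges in $\gamma$. These edges lie within $(j + \frac12)\ell$ of $p$, and none is counted twice. Hence $y_j \le 2j+1 \le 3j$ for $j \geq 1$.

A cell of $T$ that shares an edge with a cell of $T_j$ belongs to $T_{j+1}$. So the edges of a cell of $T_j$ that are free in $T_{j+1}$ are also free in $T$. For $j < J$, applying (S3) to $T_{j+1}$ therefore gives
\[
(\tfrac12 + \epsilon)\, t_{j+1} \le \tfrac12 t_j + y_j + (t_{j+1} - t_j).
\]
Equivalently, $t_j \le \theta\, t_{j+1} + 2y_j$. Iterating, and using the last inequality in \eqref{Eqn:Constants}, we get
\begin{equation}\label{Eqn:Iterate}
t_i \le 2\sum_{j=i}^{J-1} \theta^{j-i} y_j + \frac12 \qquad \text{for } 1 \le i \le M.
\end{equation}

We apply this twice. For $i = M$, it gives $t_M < B$. By the choice of $T$, this forces $T_M = \calH_M$. Consequently, an edge of a cell of $T_{M-1}$ is free in $T$ if and only if it is free in $\calH$. Lemma~\ref{Lem:Half} applies to these cells, and shows that $y_j = 0$ for $j < M$.

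Now \eqref{Eqn:Iterate} with $i = 1$, together with the first inequality in \eqref{Eqn:Constants}, gives $t_1 < 1$. But an edge of $\gamma$ at $p$ begins a returning gallery, whose first cell lies in $\calH_1 = T_1$. This is a contradiction.
\end{proof}

\subsection{The dual cube complex}

\begin{proof}[Proof of Theorem~\ref{Thm:Criterion}]
Choose $K$ satisfying \eqref{Eqn:K1} and \eqref{Eqn:K2}. By Lemma~\ref{Lem:Separates}, the walls make $X^{(0)}$ into a $G$--invariant wallspace. Sageev's construction \cite{Sag95, HruskaWise} gives an action of $G$ on a CAT(0) cube complex $\mathcal X$. It also gives an equivariant map $X^{(0)} \to \mathcal X^{(0)}$, such that the combinatorial distance between the images of $x$ and $y$ is the number of walls separating $x$ from $y$.

Apply Proposition~\ref{Prop:Separation} at points spaced $3M\ell$ apart along a geodesic from $x$ to $y$. We obtain at least $\dist(x,y)/(3M\ell)$ distinct walls, each crossing that geodesic exactly once. These walls separate $x$ from $y$. Hence the action on $\mathcal X$ is proper.

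The group $G$ is hyperbolic by (S1). A theorem of Sageev \cite{Sag97} says that a hyperbolic group acts cocompactly on the cube complex dual to finitely many orbits of quasiconvex walls with cocompact stabilizers; see also \cite[Section 7]{HruskaWise}. Corollary~\ref{Cor:Quasiconvex} verifies these hypotheses.
\end{proof}

\begin{named}{Theorem~\ref{Thm:Cubulated}}
Let $d < 1/4$. With overwhelming probability, a random group at density $d$ acts freely and cocompactly on a CAT(0) cube complex.
\end{named}

\begin{proof}
Corollary~\ref{Cor:Sparse} and Theorem~\ref{Thm:Criterion} give a proper cocompact action. It is free because the group is torsion-free.
\end{proof}

\section{Property (T)}\label{Sec:Kazhdan}

Let $\Gamma$ be a group with a finite symmetric generating set $\Sigma$, and let $\mu$ be the uniform probability measure on $\Sigma$. For a unitary representation $\pi$ and a finitely supported measure $\nu$, write $\pi(\nu) = \sum_g \nu(g)\pi(g)$. We use the standard spectral form of property (T): a quotient of $\Gamma$ has this property if there is $t_0 < 1$ such that the spectrum of $\pi(\mu)$ misses $(t_0,1)$ for every unitary representation $\pi$ of that quotient.

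\subsection{Sampling displacements}
Given $\pi$ and a vector $\xi$, define
\[
E(g) = \|\pi(g)\xi - \xi\|^2.
\]
Then $E(g) = E(g^{-1})$, and $\sqrt{E}$ is subadditive. Put $E_\Sigma = \max_{s \in \Sigma} E(s)$. Let $\calB \subset \Gamma$ be a set of $b$ elements, each a product of at most $\ell$ elements of $\Sigma$.

The next lemma says that slightly more than $b$ samples suffice to estimate an average of $E$ over $\calB \cdot \calB$, for all representations at once. The use of Grothendieck's inequality to pass from cuts to vectors is familiar from \cite{AlonNaor}.

\begin{lemma}\label{Lem:Sampling}
Let $(x_1,y_1), \ldots, (x_k,y_k)$ be independent, identically distributed elements of $\calB \times \calB$. With probability at least $1 - e^{-b}$, every $\pi$ and $\xi$ satisfy
\[
\Big| \frac1k \sum_{i=1}^k E(x_iy_i) - \mathbb{E}\, E(x_1y_1) \Big| \le 20\, \ell^2 \sqrt{b/k}\; E_\Sigma .
\]
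\end{lemma}

\begin{proof}
Let $Z(x,y)$ be the empirical frequency of $(x,y)$ minus its probability. For fixed functions $u, v \colon \calB \to \{\pm 1\}$, Hoeffding's inequality gives
\[
\mathbb{P}\Big( \sum_{x,y} Z(x,y)\, u(x) v(y) > \sqrt{5b/k} \Big) \le e^{-5b/2}.
\]
There are $4^b$ pairs $(u,v)$. So, with probability at least $1 - e^{-b}$, none of these events occurs. Grothendieck's inequality, whose real constant is less than $2$, then gives
\begin{equation}\label{Eqn:Grothendieck}
\Big| \sum_{x,y} Z(x,y) \langle u(x), v(y) \rangle \Big| \le 5 \sqrt{b/k}\; \max \|u\| \, \max \|v\|
\end{equation}
for all maps $u,v$ from $\calB$ to any real Hilbert space.

Now fix $\pi$ and $\xi$, and regard the representation as real. Put $\rho = \ell \sqrt{E_\Sigma}$, which we may assume is positive. For $x,y \in \calB$, the vectors $f(x) = \pi(x^{-1})\xi - \xi$ and $g(y) = \pi(y)\xi - \xi$ have norm at most $\rho$. We have
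\[
E(xy) = \|g(y) - f(x)\|^2 = \langle u(x), v(y) \rangle,
\]
where
\[
u(x) = \big( \|f(x)\|^2/\rho,\ \rho,\ \sqrt2 f(x) \big), \qquad
v(y) = \big( \rho,\ \|g(y)\|^2/\rho,\ -\sqrt2\, g(y) \big).
\]
These vectors have norm at most $2\rho$, so \eqref{Eqn:Grothendieck} completes the proof.
\end{proof}

\begin{proposition}\label{Prop:TwoPieces}
Let $\nu, \nu'$ be symmetric probability measures on $\calB \cdot \calB$. Let $(w_1,w_1'), \ldots, (w_k,w_k')$ be independent, identically distributed pairs of elements of $\calB \cdot \calB$. Suppose that the laws of $w_1$ and $w_1'$ are within total variation distance $\tau$ of $\nu$ and $\nu'$, respectively.

With probability at least $1 - 2e^{-b}$, every unitary representation $\pi$ of $\Gamma$ that kills all the products $w_iw_i'$ satisfies the operator inequality
\[
\pi(\nu) - \pi(\nu') \le 40\, |\Sigma|\, \ell^2 \big( \sqrt{b/k} + \tau \big) \big( 1 - \pi(\mu) \big).
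\]
\end{proposition}

\begin{proof}
Fix a factorization of each element of $\calB \cdot \calB$. Apply Lemma~\ref{Lem:Sampling} to the $w_i$, and separately to the $w_i'$. If $\pi$ kills $w_iw_i'$, then $E(w_i) = E(w_i')$, so the two empirical averages coincide. Since $0 \le E \le 4\ell^2 E_\Sigma$ on $\calB \cdot \calB$, it follows that
\[
2 \big\langle (\pi(\nu) - \pi(\nu'))\xi, \xi \big\rangle = \int E \, d\nu' - \int E \, d\nu \le \ell^2 \big( 40\sqrt{b/k} + 8\tau \big) E_\Sigma .
\]
Finally, $E_\Sigma \le \sum_{s \in \Sigma} E(s) = 2|\Sigma| \langle (1 - \pi(\mu))\xi, \xi \rangle$.
\end{proof}

\subsection{Random groups}
Now let $\Gamma = F_m$, with its standard symmetric generating set. Let $\mu_n$ be the uniform measure on reduced words of length $n$. Then $\pi(\mu_n) = \varphi_n(\pi(\mu))$, where the polynomials $\varphi_n$ are defined by $\varphi_0 = 1$, $\varphi_1(t) = t$, and
\begin{equation}\label{Eqn:Recurrence}
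(q+1)\, t\, \varphi_n(t) = q\, \varphi_{n+1}(t) + \varphi_{n-1}(t).
\end{equation}
For $\alpha \in [\sqrt q, q]$, put
\[
t(\alpha) = \frac{\alpha + q/\alpha}{q+1}.
\]
This is an increasing function, and $t(q) = 1$.

\begin{lemma}\label{Lem:Polynomials}
If $t = t(\alpha)$ and $n < n'$, then $\varphi_n(t) - \varphi_{n'}(t) \geq (1-t)(\alpha/q)^n$.
\end{lemma}

\begin{proof}
We suppress the variable $t$. Equation~\eqref{Eqn:Recurrence} can be rewritten in two ways:
\begin{align*}
\varphi_{n+1} - \tfrac{\alpha}{q} \varphi_n &= \tfrac1\alpha \big( \varphi_n - \tfrac{\alpha}{q} \varphi_{n-1} \big), \\
q(\varphi_n - \varphi_{n+1}) &= (\varphi_{n-1} - \varphi_n) + (q+1)(1-t)\varphi_n .
\end{align*}
Since $t \geq \alpha/q$, the first identity gives $\varphi_n \geq (\alpha/q)^n$ by induction. The second then gives $\varphi_n - \varphi_{n+1} \geq (1-t)\varphi_n \geq 0$, again by induction.
\end{proof}

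\begin{theorem}\label{Thm:Spectrum}
Let $1/4 < d < 1/2$ and $0 < \eta < d - 1/4$, and put $\alpha_0 = q^{5/4 - d + \eta}$. With overwhelming probability, for every unitary representation $\pi$ of a random group at density $d$, the spectrum of $\pi(\mu)$ misses the interval $(t(\alpha_0), 1)$.
\end{theorem}

\begin{proof}
Write $\ell = n + n'$ with $n' - n \in \{1,2\}$. Cut the $i$-th relator into a prefix $w_i$ of length $n$ and a suffix $w_i'$ of length $n'$. Both lie in $\calB \cdot \calB$, where $\calB$ is the ball of radius $\ell/4 + 1$. Here $b$ is comparable to $q^{\ell/4}$, and $k = \lfloor q^{d\ell} \rfloor$.

We check that the two pieces are nearly uniform. Let $Q$ be the matrix indexed by $\Sigma$ with $Q_{ss'} = 0$ if $s' = s^{-1}$, and $Q_{ss'} = 1$ otherwise. It is symmetric, with eigenvalue $q$ on constant vectors and eigenvalues $\pm 1$ on their orthogonal complement. The number of cyclically reduced words of length $\ell$ with a given reduced prefix or suffix of length $j$ is an entry of $Q^{\ell - j + 1}$. So this number is $q^{\ell-j+1}/(2m) + O(1)$.

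Thus Proposition~\ref{Prop:TwoPieces} applies with $\nu = \mu_n$, $\nu' = \mu_{n'}$, and $\tau = O(q^{-\ell/2})$. Both sides of its conclusion are polynomials in $\pi(\mu)$. Hence every $t$ in the spectrum of $\pi(\mu)$ satisfies
\begin{equation}\label{Eqn:SpectralBound}
\varphi_n(t) - \varphi_{n'}(t) \le c\, \ell^2 q^{(1/8 - d/2)\ell} (1-t),
\end{equation}
where $c$ depends only on $m$. If $t = t(\alpha) < 1$, we may apply Lemma~\ref{Lem:Polynomials} and divide by $1-t$. Since $n \le \ell/2$, we get
\[
(\alpha/q)^{\ell/2} \le c\, \ell^2 q^{(1/8 - d/2)\ell}.
\]
For large $\ell$, this implies $\alpha \le \alpha_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Kazhdan}]
In Theorem~\ref{Thm:Spectrum} we have $\alpha_0 < q$, and so $t(\alpha_0) < 1$.
\end{proof}

\subsection{Beyond free groups}
Let $\mathrm{reg}$ denote the regular representation. Recall that $\Gamma$ has \emph{rapid decay} if there is a polynomial $P$ such that $\|\mathrm{reg}(f)\| \le P(L)\|f\|_2$ for every function $f$ supported in $B_L$. We use this to find products of independent random elements among the relators. For hyperbolic groups, the underlying fact that random walks with steps uniform in a large ball have nearly maximal entropy appears in \cite{GMM}.

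\begin{proof}[Proof of Theorem~\ref{Thm:Quotients}]
Put $\lambda = \lambda_\Gamma > 1$ and $\eta = (d - 1/4)/8$. By submultiplicativity, $\lambda^r \le |B_r| \le \lambda^{r + o(r)}$. Fix $L$ with $P(L)^2 \le \lambda^{\eta L}$, and take $\Sigma = B_L$. Put $j = \lfloor \ell/L \rfloor$.

The measure $\mu^{*j}$ is supported in $B_\ell$. Let $\psi(g) = |B_\ell|\, \mu^{*j}(g)$ be its density with respect to the uniform measure there. For large $\ell$, rapid decay gives
\[
\int \psi \, d\mu^{*j} = |B_\ell| \, \|\mu^{*j}\|_2^2 \le |B_\ell| \left( \frac{P(L)^2}{|B_L|} \right)^{j} \le \lambda^{2\eta\ell}.
\]
By Markov's inequality, the set $\Omega = \{\psi \le \lambda^{3\eta\ell}\}$ has $\mu^{*j}(\Omega) \geq 1 - \lambda^{-\eta\ell}$.

Discard the relators outside $\Omega$. Independently retain each relator $r \in \Omega$ with probability $\psi(r)\lambda^{-3\eta\ell}$. A given relator survives with probability at least $\frac12 \lambda^{-3\eta\ell}$. So, with overwhelming probability, at least $k = \lceil \lambda^{(d - 4\eta)\ell} \rceil$ of them survive. Conditioned on this event, the first $k$ survivors are independent, with law $\mu^{*j}$ conditioned on $\Omega$.

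Write each of these survivors as $g_1 \cdots g_j$, choosing the tuple independently from $\mu^{\otimes j}$ conditioned on its product. The law of the tuple is within $\tau = \lambda^{-\eta\ell}$ of $\mu^{\otimes j}$. Let $j = n + n'$ with $n' - n \in \{1,2\}$, and cut the product after $n$ terms. Apply Proposition~\ref{Prop:TwoPieces} with $\nu = \mu^{*n}$, $\nu' = \mu^{*n'}$, and $\calB = B_{\ell/4 + L}$. For large $\ell$ we have $b/k \le \lambda^{-3\eta\ell}$.

We conclude that, with overwhelming probability, the following holds for every unitary representation $\pi$ of the quotient. Each $t \in (0,1)$ in the spectrum of $\pi(\mu)$ satisfies
\[
t^n(1-t) \le t^n - t^{n'} \le 80\, |B_L|\, \ell^2 \lambda^{-\eta\ell} (1-t) \le \tfrac12 (1-t).
\]
Thus $t \le 2^{-1/n}$, and the quotient has property (T).
\end{proof}

\section{Growth of subgroups}\label{Sec:Growth}

We now return to the question of Dahmani, Futer, and Wise. The first half of the proof below is a word metric version of the result of Li and Wise \cite{LiWise}.

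\begin{proof}[Proof of Theorem~\ref{Thm:Growth}]
Suppose that $d < 1/4$. By Theorem~\ref{Thm:Cubulated} and \cite{Agol, HaglundWise}, the group $G$ is virtually compact special, and its quasiconvex subgroups are separable. So a finite index subgroup splits non-trivially over the stabilizer of an essential hyperplane, which is quasiconvex.

We may arrange that the underlying graph of the splitting contains a cycle. Indeed, for an amalgam, separability gives a finite quotient in which the image of the edge group is proper in the image of each vertex group. The kernel then splits over a finite graph in which all degrees are at least $2$.

Call the resulting finite index subgroup $G'$. A non-separating edge of the graph defines a surjection $G' \to \ZZ$. Its kernel $H_\infty$ is the fundamental group of an infinite cyclic cover of the graph of groups. Exhausting this cover by finite connected subgraphs expresses $H_\infty$ as an increasing union of subgroups $H_j$. Each subgraph embeds in a finite cyclic cover. So $H_j$ is a vertex group in a splitting of a finite index subgroup of $G$ over quasiconvex subgroups. Hence $H_j$ is quasiconvex \cite[Proposition 1.2]{Bowditch}, and it has infinite index.

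The subgroup $H_\infty$ is co-amenable in $G$, so $\lambda_{H_\infty} = \lambda_G$ by \cite{CDS}. The growth rate of a subgroup of a hyperbolic group is the supremum of the growth rates of its finitely generated subgroups; see \cite[Theorem A]{Yang} or \cite{CLWY}. Therefore $\lambda_{H_j} \to \lambda_G$.

Now suppose that $d > 1/4$, and let $\alpha_0$ be as in Theorem~\ref{Thm:Spectrum}. Let $H \subset G$ have infinite index, and let $\alpha$ be the growth rate of its preimage in $F_m$. Lifting geodesic words shows that $\lambda_H \le \alpha$. We claim that $\alpha \le \alpha_0$, and may assume that $\alpha > \sqrt q$.

Let $\pi$ be the representation of $G$ on $\ell^2(G/H)$. Grigorchuk's cogrowth formula \cite{Grigorchuk} says that the top of the spectrum of $\pi(\mu)$ is $t(\alpha)$. If this number were $1$, then by Theorem~\ref{Thm:Spectrum} it would be isolated in the spectrum, hence an eigenvalue. This is impossible, since $G/H$ is infinite. So $t(\alpha) \le t(\alpha_0)$, and
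\[
\lambda_H \le \alpha \le q^{5/4 - d + \eta}.
\]
By Theorem~\ref{Thm:Hyperbolic}, we also have $\lambda_G \geq q^{1-\eta}$. Since $\eta$ can be taken arbitrarily small, the result follows.
\end{proof}

\section{Open problems}\label{Sec:Problems}

\begin{prob}
Decide what happens at density exactly $1/4$, where neither of our arguments applies. The proof of \eqref{Eqn:SpectralBound} gives property (T) as soon as there are $\ell^5 q^{\ell/4}$ relators. Is there a range of sizes in which a random group is neither cubulated nor Kazhdan?
\end{prob}

\begin{prob}
For $d > 1/4$, find the limiting value of $\sup_H \log \lambda_H / \log \lambda_G$, taken over infinite index quasiconvex subgroups. Theorem~\ref{Thm:Growth} bounds it by $5/4 - d$. Does it tend to $1$ as $d$ decreases to $1/4$, or does the gap open with a jump?
\end{prob}

\begin{prob}
Futer and Wise \cite{FW} cubulated random quotients of a cubulated hyperbolic group $\Gamma$, at densities that depend on the growth rates of its hyperplane stabilizers. For relators sampled from balls, Theorem~\ref{Thm:Quotients} rules out infinite cubulated quotients above density $1/4$. Is $1/4$ the exact threshold when every hyperplane stabilizer $H$ satisfies $\lambda_H < \sqrt{\lambda_\Gamma}$? Closed surface groups are the first case to consider.
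\end{prob}

\end{document}
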